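\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\No}{\mathbf{No}}
\newcommand{\On}{\mathbf{On}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rs}{{}^{*}\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\pinf}{^{>,\succ}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
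\renewcommand{\succeq}{\succcurlyeq}

\begin{document}

\title{A transfer principle for the hyperserial field\\ of surreal numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct real analytic hyperlogarithms of every countable strength. We prove that the surreal numbers, with the hyperlogarithms of Bagayoko and van der Hoeven, form an elementary extension of the resulting expansion of the real field. We also show that $\No$ is weakly o-minimal when equipped with its hyperlogarithms of all ordinal strengths, and that all hyperserial fields with bijective hyperlogarithms have the same first order theory in this language.
\end{abstract}

\section{Introduction}

Conway's surreal numbers \cite{Con} form a real closed field $\No$ which contains $\R$ and all ordinals. Gonshor \cite{Gon} defined an exponential function on $\No$. Van den Dries and Ehrlich \cite{DE} proved that his definition is correct in a strong sense: with this function and the restricted analytic functions, $\No$ is an elementary extension of $\R$.

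Bagayoko and van der Hoeven \cite{BH1}, continuing their work with Mantova \cite{BHM}, went far beyond the exponential. For every ordinal $\mu$ they defined a strictly increasing bijection $L_{\omega^\mu}$ of the class $\No\pinf$ of positive infinite numbers. These \emph{hyperlogarithms} satisfy $L_1=\log$ and
\[ L_{\omega^{\mu+1}}\circ L_{\omega^\mu}=L_{\omega^{\mu+1}}-1, \]
and they make $\No$ a hyperserial field in the sense of \cite{BHK}.

Their definition uses Conway brackets and involves no real function other than the logarithm. This paper has two aims. One is to show that the surreal hyperlogarithms of countable strength nevertheless obey exactly the same first order laws as suitable real analytic functions. The other is to describe the sets that are definable from hyperlogarithms of arbitrary strength.

\subsection{Motivation and background}

The program of \cite{ADH} seeks to identify three kinds of infinite quantities: surreal numbers, formal series, and germs of real functions. At the hyperexponential level, numbers and series are related by \cite{DHK,BHK,BH1,BH2}. The relation with real functions is harder to establish. If $\mu$ is a limit ordinal, then no functional equation characterizes $L_{\omega^\mu}$. If $\mu$ is a successor, then the functional equation determines a real solution only up to a periodic perturbation. Moreover, the surreal functions are governed by infinite formal sums, which for real functions can only hold as asymptotic expansions. One has to show that no first order formula detects the remainders.

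Real analytic solutions of the functional equations were found by Kneser \cite{Kne} for $\mu=1$ and by Schmeling \cite{Sch} for finite $\mu$. Boshernitzan \cite{Bos} showed that Hardy fields can contain transexponential germs, and Padgett \cite{Pad} constructed such a Hardy field which is closed under composition. Fu \cite{Fu} studies the o-minimality problem for a real solution with $\mu=1$. Our subject is the whole transfinite hierarchy and its relation with $\No$.

\subsection{Overview and main results}

Section~\ref{s-basic} contains reminders. Our main external tool is the theorem of Cluckers and Lipshitz \cite{CL} that fields of well-based series are o-minimal for a large class of restricted power series.

In Section~\ref{s-towers} we isolate the properties of hyperlogarithms that we need, under the name of \emph{tower}. A \emph{real tower} is a family $(\lambda_\mu)_{\mu<\omega_1}$ of real analytic germs at $+\infty$ with $\lambda_0=\log$ and $\lambda_{\mu+1}\circ\lambda_\mu=\lambda_{\mu+1}-1$, subject to some crude polynomial bounds. Represent each $\lambda_\mu$ by a function which is analytic near a half-line $[c_\mu,\infty)$, and give it the value $0$ below $c_\mu$. Let $\R_\hyp$ be the ordered field of reals with these functions and all restricted analytic functions.

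Call a hyperserial field $\T$ \emph{hyperexponentially closed} if all its hyperlogarithms are bijections of $\T\pinf$. By \cite[Theorem~1.1]{BH1}, this holds for $\No$. Such a field becomes a structure $\T_\hyp$ for the language of $\R_\hyp$. Restricted analytic functions are evaluated by Taylor expansion, and so is $\lambda_\mu$ at finite arguments $\ge c_\mu$. Below $c_\mu$ the value is $0$. On $\T\pinf$, we interpret $\lambda_\mu$ as $L_{\omega^\mu}$.

Section~\ref{s-smooth} gives a criterion for the elementary equivalence of two fields with restricted smooth functions. In Section~\ref{s-ext} we use it to extend partial isomorphisms between $\T$ and a nonstandard extension of $\R$. The key step replaces a hyperlogarithm, near an infinite point, by an interpolating polynomial. The type of the coefficients of this polynomial turns out to be independent of the nodes, and to be the same in both fields. Brouwer's fixed point theorem then moves solutions from one field to the other. In Section~\ref{s-final} we obtain the following results.

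\begin{theorem}\label{th-transfer}
Real towers exist. For every real tower, $\R_\hyp$ is o-minimal and $\No_\hyp$ is an elementary extension of $\R_\hyp$. The same holds for every hyperexponentially closed hyperserial field in place of $\No$.
\end{theorem}

The second theorem does not mention real towers and has no countability restriction. Let $\T_\On$ be the ordered field $\T$ with the restricted analytic functions and all the functions $L_{\omega^\mu}$, $\mu\in\On$, extended by $0$ outside $\T\pinf$.

\begin{theorem}\label{th-all}
Let $\T=\R[[\fM]]$ be a hyperexponentially closed hyperserial field.
\begin{enumerate}[a)]
\item $\T_\On$ is weakly o-minimal: every definable subclass of $\T$ is a finite union of convex classes. If the hyperlogarithms are restricted to $[a,\infty)$ for some $a\in\T\pinf$, then the resulting structure is o-minimal.
\item $\T_\On$ is elementarily equivalent to $\No_\On$.
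\item If $\mathbb U=\R[[\fN]]$, with $\fN\subseteq\fM$, is a hyperexponentially closed hyperserial subfield of $\T$, then $\mathbb U_\On$ is an elementary substructure of $\T_\On$.
\end{enumerate}
\end{theorem}

Thus any system of equations and inequalities in hyperlogarithms and hyperexponentials with a surreal solution has a solution in every such subfield of $\No$ that contains its coefficients. For growth rates of real functions, we get the following.

\begin{corollary}\label{cor-germs}
Fix a real tower.
\begin{enumerate}[a)]
\item If $f$ is definable in $\R_\hyp$, then $f(t)>0$ for all large real $t$ if and only if $f(\omega)>0$ in $\No$.
\item Let $\mathcal H\supseteq\R$ be a Hardy field such that $\lambda_\mu\circ f\in\mathcal H$ for all $f\in\mathcal H\pinf$ and $\mu<\omega_1$. Then there is an ordered field embedding $j:\mathcal H\to\No$ over $\R$ with $j(\lambda_\mu\circ f)=L_{\omega^\mu}(j(f))$ for all such $f$ and $\mu$.
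\end{enumerate}
\end{corollary}

Our languages do not have symbols for arbitrary infinite series of hyperlogarithms, and we make no claim about derivations on $\No$.

Several ideas in the proof come from elsewhere. The order in which logarithms and exponentials are adjoined follows van den Dries, Macintyre and Marker \cite{DMM}. Lemma~\ref{l-finite} is a desingularization argument in the manner of \cite{Wil,JW}, and Lemma~\ref{l-end} adapts Gabrielov's argument \cite{Gab}. Iterated logarithmic derivatives of transexponential germs are used in \cite{Bos,ADH2}. Generic Taylor coefficients are a source of o-minimality in \cite{LG}, and generic functions are compared with generic polynomials in \cite{Koi}.

\section{Basic notions}\label{s-basic}

\subsection{Conventions}

Let $\cL_\an$ be the language of ordered rings, together with constants for the reals and a symbol for each function on a compact real box which is analytic near that box. Such a symbol takes the value $0$ outside its box. Let $T_\an$ be the theory of $\R$ in this language. Statements about class-sized structures are to be read one formula at a time.

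A model $\T$ of $T_\an$ carries the valuation $v$ whose ring is the convex hull of $\R$. The relations $\preceq$, $\prec$, $\asymp$, $\sim$ between elements refer to $v$. We put $\Gamma_K:=v(K^\times)$ for a subfield $K$, and $\T\pinf:=\{a\in\T:a>\R\}$. We also write
\[ a\approx b\quad\Longleftrightarrow\quad a-b\preceq 1 . \]

Fix a regular cardinal $\kappa>2^{2^{\aleph_0}}$, and call a set \emph{small} if its cardinality is below $\kappa$. Fix a $\kappa$-saturated elementary extension $\Rs$ of the expansion of $\R$ by all relations and functions. Its definable sets are called \emph{internal}.

We use the basic theory of o-minimal fields \cite{vdD}. This includes the mean value theorem, the implicit function theorem, and Brouwer's theorem for definable continuous self-maps of closed bounded boxes \cite{BO}. Definably closed subsets are elementary substructures. If $K$ is one of them, then $K\langle y\rangle$ denotes the definable closure of $K$ and the tuple $y$. The type of a single element over $K$ is determined by its cut.

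\subsection{Tame structures}

\begin{definition}
An o-minimal expansion of a model of $T_\an$ is \textbf{tame} if for every definable unary function $f$ there are finitely many triples $(a,c,q)$, with $a,c$ in the field and $q\in\Q$, such that every $x$ satisfies $f(x)=0$ or
\[ \frac12\le\frac{f(x)}{c\,|x-a|^q}\le2 \]
for one of these triples.
\end{definition}

A tame structure is polynomially bounded. By \cite{Mil}, so is every structure that is elementarily equivalent to it.

\begin{lemma}\label{l-val}
Let $K$ be an elementary substructure of a tame structure $N$.
\begin{enumerate}[a)]
\item If $y\in N\setminus K$ and $v(y-K)\subseteq\Gamma_K$, then $\Gamma_{K\langle y\rangle}=\Gamma_K$.
\item Let $i:K\to N^*$ be an elementary embedding, and let $y$ and $y^*$ be $d$-tuples of positive elements of $N$ and $N^*$. Assume that for all $k\in K^>$ and $q\in\Q^d\setminus\{0\}$, the power products $ky^q$ and $i(k)(y^*)^q$ are both infinite or both infinitesimal. Then $i$ extends to an elementary embedding of $K\langle y\rangle$ which sends $y$ to $y^*$, and
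\[ \Gamma_{K\langle y\rangle}=\Gamma_K+\Q\,vy_1+\dots+\Q\,vy_d . \]
\end{enumerate}
\end{lemma}

\begin{proof}
For a single element $y$, every non-zero element of $K\langle y\rangle$ is $\asymp c|y-a|^q$ for some $a,c\in K$ and $q\in\Q$. This gives a), as well as the value group in b) for $d=1$. Now argue by induction on $d$. Every positive $z\in K\langle y_1,\dots,y_{d-1}\rangle$ is $\asymp ky_1^{q_1}\cdots y_{d-1}^{q_{d-1}}$ for suitable $k$ and $q_j$, and elementary maps preserve $\asymp$. So $y_d\not\asymp z$, and $y_d<z$ if and only if $y_d^*$ is less than the image of $z$. Hence $y_d$ and $y_d^*$ realize corresponding cuts, and the case $d=1$ gives the value group.
\end{proof}

\subsection{Fields of well-based series}

Let $\fM$ be a divisible ordered abelian group, written multiplicatively. We write $\R[[\fM]]$ for the field of series whose support is a well-based set. Taylor expansion makes it a model of $T_\an$ \cite{DMM}.

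\begin{theorem}[{\cite[Section~3]{CL}}, extending \cite{CLR}]\label{th-CL}
Assume that $\fM$ is a set. Consider all series $\sum_{\fm}f_\fm\fm$ with well-based support whose coefficients $f_\fm\in\R[[X_1,\dots,X_n]]$ converge on a common polydisc of radius $>1$. The expansion of $\R[[\fM]]$ by the functions which they define on $[-1,1]^n$ is o-minimal.
\end{theorem}

We call $\sum_kc_kX^k$ an \emph{entire series} if $(c_k)$ is a well-based, i.e.\ summable, family in $\R[[\fM]]$. It defines a function on $[-n,n]$ for each $n\in\N$.

\begin{proposition}\label{p-hahn}
Expand $\R[[\fM]]$ by the restricted analytic functions and by a set of entire series, restricted to intervals $[-n,n]$. This structure is tame. If $\fN\subseteq\fM$ is a divisible subgroup such that $\R[[\fN]]$ contains all coefficients of these series, then $\R[[\fN]]$ is an elementary substructure.
\end{proposition}

\begin{proof}
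Assume first that $\fM$ is a set. An entire series can be rewritten as $\sum f_\fm\fm$ with polynomials $f_\fm$. So the structure is o-minimal by Theorem~\ref{th-CL}. Each homomorphism $\chi:\fM\to\R^>$ which is trivial on $\fN$ induces an automorphism $\sum a_\fm\fm\mapsto\sum a_\fm\chi(\fm)\fm$ of the structure. Since $\fM/\fN$ is a $\Q$-vector space, the common fixed field of these automorphisms is $\R[[\fN]]$. This field is therefore definably closed, hence an elementary substructure.

Let $f$ be definable and let $p$ be a non-realized $1$-type over $\R[[\fM]]$. This field is spherically complete with residue field $\R$. So a realization of $p$ has a best approximation $a$ in the field, and their difference has a new valuation. Thus $p$ is realized by $a\pm\fn$ in an elementary extension of the form $\R[[\fM\fn^\Q]]$. There, $f(a\pm\fn)$ is zero or $\sim c\fn^q$ with $c\in\R[[\fM]]$ and $q\in\Q$. Hence $p$ contains one of the formulas in the definition of tameness. The same is trivially true of realized types, and compactness gives a finite list.

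If $\fM$ is a proper class, then take the directed union over its divisible subgroups that are sets.
\end{proof}

\section{Towers of hyperlogarithms}\label{s-towers}

\subsection{Tempered and slow functions}

Let $\T$ be a model of $T_\an$ with $\T\neq\R$. Assume given an isomorphism of ordered groups $\log:\T^>\to\T$ which agrees with the restricted analytic logarithms and satisfies $\log x<x$. We write $\log_n$ and $\exp_n$ for the iterates of $\log$ and of its inverse. Derivatives are taken in the $\varepsilon$-$\delta$ sense.

A strictly increasing $C^\infty$ map $G:\T\pinf\to\T\pinf$ with $G'>0$ is \emph{tempered} if each of the functions $1/G',G,G',G'',\dots$ is bounded in absolute value by some power $x^C$ with $C\in\N$. Composites of tempered maps are tempered. We call $G$ \emph{slow} if $G\circ\exp_n$ is tempered for all $n\in\N$.

\begin{lemma}\label{l-slow}
Let $G$ be slow. The following hold at every $x\in\T\pinf$.
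\begin{enumerate}[a)]
\item $G\prec x$, \ $\log G'+\log x\preceq\log_2x$, \ and \ $G^{(k)}\preceq x^{1-k}G'$ for $k\ge1$.
\item The functions $u_0:=x$ and $u_{k+1}:=u_k'/(u_kG')$ are defined, and for $k\ge1$ we have
\[ u_k\sim\frac1{G'\,x\log x\cdots\log_{k-1}x},\qquad\log u_k\sim\log_{k+1}x . \]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_j:=\log_jx$, $G_j:=G\circ\exp_j$ and $\partial_j:=d/dx_j$, so that $\partial_{j+1}=x_j\partial_j$. We have $G=G_1(x_1)\prec x$ and
\[ \log G'=-x_1-x_2+(\log G_2')(x_2). \]
The last term is $\preceq x_3$, and all derivatives of $\log G_2'$ are polynomially bounded. Hence $\partial_1^j\log G'\preceq1$ for all $j\ge1$. Equivalently,
\begin{equation}\label{e-symbol}
\partial_0^j\log G'\preceq x^{-j}\qquad(j\ge1).
\end{equation}
This gives a).

Put $p_k:=1/G_k'(x_k)=1/(G'x_0\cdots x_{k-1})$. Applying a) to the slow function $G_k$ gives $\log p_k\sim x_{k+1}$. Let $\mathcal S_k$ consist of the $C^\infty$ functions $\varepsilon$ with $\partial_k^j\varepsilon\preceq x_k^{-1-j}$ for all $j\ge0$. We claim that $u_k=p_k(1+\varepsilon_k)$ with $\varepsilon_k\in\mathcal S_k$. For $k=1$ this holds with $\varepsilon_1=0$. Since $(1/G')\partial_0=p_{k+1}\partial_{k+1}$ and $p_k=x_kp_{k+1}$, the claim for $k$ yields
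\[ u_{k+1}=p_{k+1}\bigl(1+\partial_{k+1}\log p_{k+1}+\partial_{k+1}\log(1+\varepsilon_k)\bigr). \]
The second summand lies in $\mathcal S_{k+1}$, by \eqref{e-symbol} for $G_{k+1}$. So does the third, because $\partial_{k+1}^j\log(1+\varepsilon_k)\preceq x_k^{-1}$ for all $j$.
\end{proof}

\subsection{Towers}

Let $(\lambda_\mu)_{\mu<\omega_1}$ be strictly increasing bijections of $\T\pinf$. For a countable ordinal $\gamma=\omega^{\mu_1}+\dots+\omega^{\mu_r}$ with $\mu_1\ge\dots\ge\mu_r$, put
\[ L_\gamma:=\lambda_{\mu_r}\circ\dots\circ\lambda_{\mu_1},\qquad E_\gamma:=L_\gamma^{-1}. \]

\begin{definition}
The family $(\lambda_\mu)$ is a \textbf{tower} on $\T$ if
\begin{description}
\item[T1] $\lambda_0=\log$, and $\lambda_{\mu+1}\circ\lambda_\mu=\lambda_{\mu+1}-1$ for all $\mu$;
\item[T2] $H_{\eta,\rho}:=\lambda_\eta\circ E_\rho$ is tempered for all $\eta<\omega_1$ and $\rho<\omega^\eta$.
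\end{description}
\end{definition}

The \emph{transition functions} of a tower are the maps
\[ G_{\xi,\beta}:=L_\beta\circ E_\xi\qquad(\xi<\beta<\omega_1). \]
Removing the common initial part of the above sums for $\xi$ and $\beta$, we can write $G_{\xi,\beta}=L_{\beta'}\circ H_{\eta,\rho}$. So transition functions are tempered. If $\beta$ is a limit ordinal, then $G_{\xi,\beta}\circ\exp_n=G_{\xi+n,\beta}$, so $G_{\xi,\beta}$ is slow. Every transition function is a composite of slow ones and logarithms.

For a set $A\subseteq\T$, the \emph{local language} $\cL_A$ extends $\cL_\an$ by constants for the elements of $A$ and by the functions
\[ [-n,n]\longrightarrow\T,\qquad\varepsilon\longmapsto G^{(k)}(a+\varepsilon), \]
extended by $0$. Here $G$ is a transition function, $a\in A\cap\T\pinf$, $k\ge0$ and $n\ge1$. The tower is \emph{locally tame} if $\T$ is a tame $\cL_A$-structure for every $A$.

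A \emph{real tower} is a family of real analytic germs at $+\infty$ whose extensions form a tower on $\Rs$.

\begin{lemma}\label{l-approx}
Consider a locally tame tower, or the extension of a real tower to $\Rs$. Let $a$ be positive infinite, let $b\approx a$, and let $G$ be a transition function.
\begin{enumerate}[a)]
\item $G(a)\prec a$ and $G(b)-G(a)\prec1$. If $G$ is slow, then $G'(b)\sim G'(a)$.
\item If $\sigma<\omega^\theta$, then $\lambda_\theta(L_\sigma a)\approx\lambda_\theta(a)\approx H_{\theta,\sigma}(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both settings, the mean value theorem applies on $[a-n,a+n]$, and $G'$ attains its maximum there. So a) follows from Lemma~\ref{l-slow}\,a).

For $\iota<\theta$, the function $\lambda_\theta$ equals $\lambda_{\iota+1}$ or $H_{\theta,\omega^{\iota+1}}\circ\lambda_{\iota+1}$. By \textbf{T1} and a), we get $\lambda_\theta(\lambda_\iota a)\approx\lambda_\theta(a)$. Iterating gives the first relation of b). Applying it to $E_\sigma a$ gives the second.
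\end{proof}

\subsection{Hyperserial towers}

Let $\T=\R[[\fM]]$ be a hyperexponentially closed hyperserial field, and let $\mathbb L$ be the field of logarithmic hyperseries \cite{DHK}. We use the following facts; see \cite[Section~4]{BH1} and \cite{BHK}.

The group $\fM$ is divisible and $\T$ has a logarithm as above. For $a\in\T\pinf$, the map $g\mapsto g\circ a$ is an embedding of ordered fields $\mathbb L\to\T$ over $\R$. For $\varepsilon\prec a$ we have
\begin{equation}\label{e-taylor}
g\circ(a+\varepsilon)=\sum_k\frac{g^{(k)}\circ a}{k!}\,\varepsilon^k,
\end{equation}
where the family on the right is well-based. The $L_{\omega^\mu}$ are strictly increasing and satisfy the functional equations. Finally, for all ordinals $\eta$ and $\rho<\omega^\eta$, the map $L_{\omega^\eta}\circ E_\rho$ is given by composition with the series $\ell_{\omega^\eta}^{\uparrow\rho}\in\mathbb L\pinf$.

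\begin{proposition}\label{p-hyp}
Let $e:\omega_1\to\On$ be strictly increasing, with $e(0)=0$ and $e(\mu+1)=e(\mu)+1$ for all $\mu$. Then the hyperlogarithms of $\T$ of strengths $\omega^{e(\mu)}$ form a locally tame tower.
\end{proposition}

\begin{proof}
Axiom \textbf{T1} is clear. Each transition function is of the form $a\mapsto g\circ a$ with $g\in\mathbb L\pinf$. By \eqref{e-taylor} for $\varepsilon=1$, its Taylor series at $a$ is entire. The same holds for each $g^{(k)}$, and the $k$-th derivative of the function is $a\mapsto g^{(k)}\circ a$. We have $g'>0$, and every element of $\mathbb L$ is bounded in absolute value by a power of $x$. This gives \textbf{T2}. Local tameness follows from Proposition~\ref{p-hahn}.
\end{proof}

\subsection{Real towers}

\begin{proposition}\label{p-real}
There exists a real tower.
\end{proposition}

\begin{proof}
We call a real germ tempered or slow if its extension to $\Rs$ is so. Lemma~\ref{l-slow} then gives estimates at $+\infty$. Let $\eta\ge1$, and assume that the $\lambda_\theta$ with $\theta<\eta$ have been constructed. For $\rho<\rho'<\omega^\eta$ we shall have $H_{\eta,\rho}=H_{\eta,\rho'}\circ G_{\rho,\rho'}$. So it suffices to ensure \textbf{T2} for a cofinal set of $\rho$.

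\emph{Successor case.} Let $\eta=\theta+1$ and $g:=\lambda_\theta$. Eventually $g(x)\le\sqrt x$. The space of orbits of $g$ near $+\infty$ is a circle with a real analytic structure. It is therefore analytically diffeomorphic to $\R/\mathbb Z$ \cite{Gra}. Lifting the projection gives an analytic germ $\lambda$ with $\lambda'>0$ and $\lambda=\lambda\circ g+1$.

Suppose that a continuous germ $\varphi$ eventually satisfies
\[ |\varphi(x)|\le x^C\bigl(1+|\varphi(g(x))|\bigr). \]
For large $x$ and $A\ge1$, the bound $|\varphi(t)|\le At^{2C+2}$ at $t=g(x)$ implies the same bound at $t=x$. By induction over fundamental intervals, $\varphi$ is polynomially bounded. Differentiating $\lambda=\lambda\circ g+1$, we can apply this in turn to $\lambda,1/\lambda',\lambda',\lambda'',\dots$. So $\lambda_\eta:=\lambda$ is tempered, and so is $H_{\eta,\omega^\theta n}=\lambda_\eta+n$ for every $n$.

\emph{Limit case.} Let $\theta_0<\theta_1<\cdots$ be cofinal in $\eta$. Put $f_n:=\lambda_{\theta_n}$ and $f_{m,n}:=f_m\circ f_n^{-1}$. For $m>n$ the germ $f_{m,n}$ is slow. By Lemma~\ref{l-slow}\,a), we can choose reals $x_m\to\infty$ with $f_m(x_{m+1})\ge f_m(x_m)+2$ and
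\[ f_{m,n}'(t)\ge t^{-2},\qquad|f_{m,n}^{(k)}(t)|\le1\qquad(n\le m,\ 1\le k\le m,\ t\ge f_n(x_m)). \]
Take a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\chi_m:=\chi(f_m-f_m(x_m))$, and define a smooth germ $\lambda$ by
\[ \lambda'=(1-\chi_m)f_{m-1}'+\chi_mf_m'\quad\text{on }[x_m,x_{m+1}]. \]
It increases by at least $1$ on each of these intervals. For $m>n$ and $t\in f_n([x_m,x_{m+1}])$, the value $(\lambda\circ f_n^{-1})'(t)$ is a convex combination of $f_{m-1,n}'(t)$ and $f_{m,n}'(t)$, with weight $\chi(f_{m,n}(t)-f_m(x_m))$. So it is at least $t^{-2}$. When $m\ge k+2$, its $k$-th derivative is bounded by a constant depending only on $k$. Hence each $\lambda\circ f_n^{-1}$ is tempered.

By Whitney's approximation theorem \cite{Whi}, there is an analytic $\lambda_\eta$ which is as close as we like to $\lambda$ on each $[x_m,x_{m+1}]$, together with its first $m$ derivatives. Choose it so that, for $k,n\le m$, the $k$-th derivative of $(\lambda_\eta-\lambda)\circ f_n^{-1}$ is at most $t^{-2}/2$ in absolute value on $f_n([x_m,x_{m+1}])$. Then each $H_{\eta,\omega^{\theta_n}}=\lambda_\eta\circ f_n^{-1}$ is tempered.
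\end{proof}

\section{Restricted smooth functions}\label{s-smooth}

In this section, $\cL$ extends $\cL_\an$ by constants and function symbols. The function symbols of positive arity, other than the ring operations, are called \emph{basic}. Each comes with a compact box with real corners.

We only consider $\cL$-structures which are models of $T_\an$, and in which each basic function is $C^\infty$ on its box and $0$ outside. We assume that each basic symbol has designated basic symbols for its partial derivatives, and for an extension to a box which contains the original one in its interior. The local languages are of this kind.

\subsection{Regular points}

Let $N$ be an o-minimal, polynomially bounded $\cL$-structure and let $K$ be a substructure. Let $U\subseteq N^n$ be an open box with endpoints in $\R\cup\{\pm\infty\}$. We write $\cO_K(U)$ for the ring of functions on $U$ generated by $K$, the coordinates, and the functions $f(x_{j_1},\dots,x_{j_k})$, where $f$ is basic and the arguments range inside the box of $f$. This ring is closed under partial derivatives.

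A \emph{regular point} over $K$ is a non-singular zero of a tuple in some $\cO_K(U)^n$. We say that $K$ is \emph{closed} if it contains all coordinates of its regular points. In particular, $K$ is then a field.

A \emph{curve} over $K$ is a set
\[ V=\{x\in U:f(x)=0,\ J(x)\ne0\}, \]
where $U\subseteq N^{1+n}$, $f\in\cO_K(U)^n$, and $J$ is the Jacobian determinant of $f$ in the last $n$ variables. The projection of $V$ to the first coordinate is a local homeomorphism. Hence $V$ is the disjoint union of finitely many \emph{branches}. Each branch is the graph of a continuous definable map on an open interval, whose ends we call the \emph{endpoints} of the branch.

Systems can be concatenated, and unknowns can be added for values of terms; the new Jacobian matrices are block triangular. It follows that the coordinates of the regular points over $K$ form the least closed substructure containing $K$, called its \emph{closure}. In the same way, the closure of $K\cup\{y\}$ consists of the coordinates of the points above $y$ on curves over $K$.

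\begin{lemma}\label{l-finite}
Let $K$ be closed. Every finite subset of $U$ which is defined by a Boolean combination of sign conditions on elements of $\cO_K(U)$ is contained in $K^n$.
\end{lemma}

\begin{proof}
Let $p$ lie in this set. Choose $f_1,\dots,f_k\in\cO_K(U)$ that vanish at $p$ and have independent gradients there, with $k$ maximal. If $k=n$, then $p$ is regular and we are done.

Otherwise the $f_j$ define a manifold $W$ of positive dimension near $p$. Cramer's rule gives vector fields $D_1,\dots,D_{n-k}$ with coefficients in $\cO_K(U)$ which annihilate the $f_j$ and span the tangent space of $W$ at $p$. If $g\in\cO_K(U)$ vanishes at $p$, then so do the $D_lg$, by the maximality of $k$. By induction, $g|_W$ is flat at $p$. Curve selection and polynomial boundedness then force $g$ to vanish on $W$ near $p$. So every element of $\cO_K(U)$ has constant sign on $W$ near $p$. This contradicts the finiteness of our set.
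\end{proof}

\subsection{Branches}

\begin{lemma}\label{l-end}
If $K$ is closed, then the endpoints of the branches of a curve over $K$ lie in $K\cup\{\pm\infty\}$.
\end{lemma}

\begin{proof}
Consider an endpoint in $N$. As we approach it along the branch, each coordinate has a limit in $N\cup\{\pm\infty\}$. A coordinate which tends to $\pm\infty$ is not an argument of a basic function. Replace it by its inverse and clear denominators. The Jacobian $J$ of the new system $f$ is non-zero on the transformed branch, which converges to a point $p$. After changing the box, we may assume that $p$ is interior to it.

Let $g$ be the product of $J$, the inverted coordinates, and the affine functions that define the faces of the original box in the other coordinates. Then $g\ne0$ on the branch near $p$. Moreover $g(p)=0$, since otherwise the branch would extend. The set $W:=\{f=0,\ g\ne0\}$ has dimension one, so its frontier is finite.

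By polynomial boundedness, there is an integer $e\ge1$ such that $|g(x)|\ge2|x-p|^e$ on the branch near $p$. Let $T_q$ denote the Taylor polynomial of order $3e$ at $q$. Let $Z$ be the set of $q$ in the box such that $g(q)=0$ and there are points $x\ne q$ arbitrarily close to $q$ with
\[ |T_qg(x)|\ge|x-q|^e,\qquad|T_qf(x)|\le|x-q|^{3e}. \]
By Taylor's formula, $p\in Z$. By Tarski's theorem, $Z$ is defined by sign conditions on polynomials in the derivatives of $f$ and $g$ at $q$.

Let $q\in Z$, let $x$ be as above, and put $r:=|x-q|$. With implied constants in $N$ that do not depend on $x$, we have $f(x)=O(r^{3e})$ and $1/J(x)=O(r^{-e})$. For small $r$, the quantitative inverse function theorem gives a zero of $f$ at distance $O(r^{2e})$ from $x$. Since $|g(x)|\ge r^e/2$, this zero lies in $W$. So $q$ is in the frontier of $W$. Hence $Z$ is finite, and Lemma~\ref{l-finite} shows that the coordinates of $p$ lie in $K$.
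\end{proof}

\begin{proposition}\label{p-closed}
Every closed substructure of $N$ is an elementary substructure.
\end{proposition}

\begin{proof}
We may assume that $N$ is sufficiently saturated. Let $K$ be closed and $y\notin K$. Consider finitely many curves over $K$, and finitely many functions $g$ over $K$ on their fibre products.

Apply Lemma~\ref{l-end} to these curves, and to the curves obtained by adding an unknown $w$ and an equation $wg=1$. We obtain an open interval $I\ni y$, with endpoints in $K\cup\{\pm\infty\}$, such that each branch that meets $I$ is defined on all of $I$, and each $g$ has constant sign along the branches over $I$. Include differences of coordinates among the $g$. Then the branches of each curve over $I$ are lexicographically ordered, independently of the abscissa.

The interval $I$ contains some $a\in K$, and all points above $a$ have their coordinates in $K$. So the number of points above $y$, and the signs of the $g$ at these points listed in lexicographic order, can be read off inside $K$.

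Now let $i:K\to K^*$ be an isomorphism of closed substructures, and let $y^*$ realize the image of the cut of $y$. For each curve, send the $j$-th point above $y$ to the $j$-th point above $y^*$ on the image curve. By the above, this defines an isomorphism between the closures of $K\cup\{y\}$ and $K^*\cup\{y^*\}$ which extends $i$.

Thus the isomorphisms between closed substructures of small enough cardinality form a back-and-forth system. In particular, $y$ has the same type over $K$ as every other element of its cut. So $K$ is definably closed.
\end{proof}

\subsection{A criterion for elementary equivalence}

\begin{theorem}\label{th-crit}
Let $N$ be an o-minimal, polynomially bounded $\cL$-structure. Let $M$ be an $\cL$-structure on $\Rs$ whose basic functions are internal. If $M$ and $N$ satisfy the same existential sentences, then $M\equiv N$.
\end{theorem}

\begin{proof}
By compactness, we may replace $N$ by an elementarily equivalent structure that contains $M$. A square system over the constants of $\cL$ has finitely many non-singular zeros in $N$. Their existence is expressed by an existential sentence, so they all lie in $M$. Thus $M$ contains a substructure which is closed in $N$. Let $K\subseteq M$ be a maximal one. By Proposition~\ref{p-closed}, it suffices to show that $K=M$.

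Suppose that $y\in M\setminus K$, and let $V$ be a curve over $K$. By Lemma~\ref{l-end}, there is an open interval $I\ni y$, with endpoints in $K\cup\{\pm\infty\}$, above which $V$ consists of $m$ branches defined on all of $I$. Along these branches, consider the coordinates, $1/J$, and the inverse distances to the faces of $U$. By polynomial boundedness and Proposition~\ref{p-closed}, they are bounded in absolute value, above $x\in I$, by
\[ c\,\Bigl(1+|x|+\sum_s|x-s|^{-1}\Bigr)^e . \]
Here $c\in K$, $e\in\N$, and $s$ runs over the endpoints of $I$ that lie in $K$.

Take $a\in I\cap K$. Between $a$ and $y$, this bound is at most an element of $M$. So the points of $V$ with coordinates in $M$ that lie above the segment from $a$ to $y$ form a closed and bounded internal set. Its projection to the segment is a local homeomorphism. By transfer from $\R$, all fibres have the same cardinality. The fibre above $a$ has $m$ points, since $K$ is closed. Hence all $m$ points of $V$ above $y$ have their coordinates in $M$. So the closure of $K\cup\{y\}$ is contained in $M$, which contradicts maximality.
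\end{proof}

\section{Extending partial isomorphisms}\label{s-ext}

\subsection{Inductive setting}

Fix a real tower, extended to $\Rs$, and a locally tame tower on a field $\T$. We use the same notation for the functions of both towers.

\begin{definition}
A \textbf{partial isomorphism} is a pair $(K,i)$ such that $K\supseteq\R$ is a small $\cL_K$-elementary substructure of $\T$, and $i:K\to\Rs$ is an $\cL_K$-elementary embedding. Here the symbol for $G^{(k)}(a+\cdot)$ is interpreted in $\Rs$ as $G^{(k)}(i(a)+\cdot)$.
\end{definition}

The pair $(\R,\mathrm{id})$ is a partial isomorphism. So is the union of a chain of partial isomorphisms, provided that it is small. For any partial isomorphism, $K\pinf$ is closed under all $L_\gamma$, and $i$ commutes with them. We say that $K$ is \emph{$E$-closed} if $K\pinf$ is also closed under all $E_\gamma$.

We say that $y\in\T\setminus K$ and $y^*\in\Rs\setminus i(K)$ \emph{match} if $i$ maps the cut of $y$ to the cut of $y^*$. In that case, $vy\notin\Gamma_K$ if and only if $vy^*\notin\Gamma_{i(K)}$.

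\subsection{Confluence}

Each enlargement of $K$ enlarges its local language. The next lemma says when the new symbols are already definable.

Let $(K,i)$ be a partial isomorphism. Let $\cL\supseteq\cL_K$ be a language interpreted in $\T$ and in $\Rs$. Let $K'\supseteq K$ be a small $\cL$-elementary substructure of $\T$, and let $i':K'\to\Rs$ be an $\cL$-elementary embedding which extends $i$.

A transition function $G$, or a composite of such functions, is \emph{good} at $z\in K'$, $z>\R$, if for each $n$ a single $\cL$-formula over $K'$ defines both $G(z+\cdot)$ in $\T$ and $G(i'(z)+\cdot)$ in $\Rs$, on $[-n,n]$. Then $G(z)\in K'$, and $G$ is good at every $z'\approx z$ in $K'$. If moreover $F$ is good at $G(z)$, then $F\circ G$ is good at $z$, by Lemma~\ref{l-approx}\,a).

We call $p\in K'$, $p>\R$, an \emph{$\eta$-anchor} if for every $\rho<\omega^\eta$ we have $L_\rho p\in K'$ and $H_{\eta,\rho}$ is good at $L_\rho p$. Every element of $K\pinf$ is an $\eta$-anchor for all $\eta$.

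\begin{lemma}\label{l-conf}
Assume that
\begin{enumerate}[i.]
\item $K'$ contains the logarithms of its positive elements, and $i'$ commutes with $\log$;
\item for all $\eta\ge1$ and all $z\in K'$ with $z>\R$, there are an $\eta$-anchor $p$ and $\gamma,\gamma'<\omega^\eta$ with $L_\gamma z\approx L_{\gamma'}p$.
\end{enumerate}
Then $(K',i')$ is a partial isomorphism.
\end{lemma}

\begin{proof}
It suffices to show that every $H_{\eta,\rho}$ is good at every $z$, since each symbol of $\cL_{K'}$ is then definable by the same formula in both fields. We use induction on $\eta$. The case $\eta=0$ follows from i and the identity $\log(z+\varepsilon)=\log z+\log(1+\varepsilon/z)$. For $\eta\ge1$, take $p,\gamma,\gamma'$ as in ii.

If $\eta$ is a limit, then choose $\theta<\eta$ with $\rho,\gamma,\gamma'<\omega^\theta$. By Lemma~\ref{l-approx}, we have $H_{\theta,\rho}(z)\approx\lambda_\theta(z)\approx\lambda_\theta(p)$. Since $H_{\eta,\omega^\theta}$ is good at $\lambda_\theta(p)$, the function $H_{\eta,\rho}=H_{\eta,\omega^\theta}\circ H_{\theta,\rho}$ is good at $z$.

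If $\eta=\theta+1$, then put $g:=\lambda_\theta$. Write $\gamma=\omega^\theta n+\sigma$, $\gamma'=\omega^\theta n'+\sigma'$ and $\rho=\omega^\theta k+\tau$, with $\sigma,\sigma',\tau<\omega^\theta$. By Lemma~\ref{l-approx},
\[ (g^{\circ n}\circ H_{\theta,\tau})(z)\approx g^{\circ(n+1)}(z)\approx g^{\circ(n'+1)}(p). \]
The function $\lambda_\eta$ differs from $H_{\eta,\omega^\theta(n'+1)}$ by a constant, so it is good at $g^{\circ(n'+1)}(p)$. By \textbf{T1},
\[ H_{\eta,\rho}=\lambda_\eta\circ g^{\circ n}\circ H_{\theta,\tau}+k+n+1 . \]
Hence $H_{\eta,\rho}$ is good at $z$.
\end{proof}

\begin{corollary}\label{c-simple}
Let $y$ and $y^*$ match. Assume that $v(y-K)\subseteq\Gamma_K$, or that $y=\exp b$ and $y^*=\exp i(b)$ with $b\in K$. Then $(K,i)$ extends to a partial isomorphism which sends $y$ to $y^*$.
\end{corollary}

\begin{proof}
Take $\cL:=\cL_K$ and $K':=K\langle y\rangle$. By o-minimality, $i$ extends to an elementary $i'$ with $i'(y)=y^*$. In the second case $vy\notin\Gamma_K$: if $y\asymp k\in K^>$, then $b-\log k$ is finite and $y\in K$.

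By Lemma~\ref{l-val}, each positive $z\in K'$ has the form $ky^qu$ with $k\in K^>$ and $u\asymp1$, where $q=0$ in the first case. The logarithm of $u$ is $\cL_\an$-definable from $u$. So $\log z\in K'$, $i'(\log z)=\log i'(z)$, and $\log z$ is at finite distance from an element of $K$. Now apply Lemma~\ref{l-conf}.
\end{proof}

\subsection{Interpolating a slow function}

The next two lemmas hold both in $\T$ and in $\Rs$. Let $G$ be a slow transition function, let $a$ be positive infinite, and let $N\ge1$. Put
\[ h:=-\log G'(a),\qquad F(\varepsilon):=G(a+\varepsilon)-G(a), \]
and consider the box
\[ B_N(G,a):=\Bigl\{(c_1,\dots,c_N):\Bigl|c_k-\frac{G^{(k)}(a)}{k!}\Bigr|\le a^{1/2-k}G'(a)\text{ for all }k\Bigr\}. \]

\begin{lemma}\label{l-interp}
Let $\varepsilon_1,\dots,\varepsilon_N\in[-n,n]$. Let $c_1X+\dots+c_NX^N$ be the polynomial that interpolates $F$ at $0,\varepsilon_1,\dots,\varepsilon_N$, with derivatives matched at repeated nodes. Then $c\in B_N(G,a)$, and $c$ depends continuously on the nodes.
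\end{lemma}

\begin{proof}
Let $R$ be the difference between $F$ and its Taylor polynomial of order $N$ at $0$. By Lemmas~\ref{l-slow} and~\ref{l-approx}, we have $R^{(k)}\preceq a^{-N}G'(a)$ on $[-n,n]$ for $k\le N+1$. By Rolle's theorem, a divided difference of order $k$ is a value of $R^{(k)}/k!$. Newton's formula now shows that the interpolating polynomial of $R$ has coefficients $\preceq a^{-N}G'(a)$. Finally, divided differences of a $C^\infty$ function are Lipschitz in each node.
\end{proof}

\begin{lemma}\label{l-coord}
There is a birational change of coordinates $(a,h,c)\mapsto(a,h,w_1,\dots,w_N)$ over $\Q$, depending only on $N$, with the following properties. For each $c\in B_N(G,a)$, it is defined at $(a,h,c)$, its inverse is defined at the image, and
\[ w_j\sim\frac1{G'(a)\,a\log a\cdots\log_ja}. \]
Moreover, $h\sim\log a$ and $\log w_j\sim\log_{j+2}a$.
\end{lemma}

\begin{proof}
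Put $t:=\log a$ and $\tilde G:=G\circ\exp$. Let $u_1,u_2,\dots$ be the values at $t$ of the functions from Lemma~\ref{l-slow}\,b) for $\tilde G$. They have the asymptotics claimed for $w_1,w_2,\dots$. In particular, their valuations are $\Q$-linearly independent, and $1\prec u_j\prec(\log t)^2$.

Put $s_j:=t^j\tilde G^{(j)}(t)$ and $D:=t\,d/dt$. We have
\[ s_1=1/u_1,\qquad s_{j+1}=Ds_j-js_j,\qquad Du_k=u_ku_{k+1}/u_1 . \]
So for $j\ge2$, the element $s_j+u_1^{-j}u_2\cdots u_j$ is given by a universal Laurent polynomial in $u_1,\dots,u_{j-1}$. The map $(u_1,\dots,u_N)\mapsto(s_1,\dots,s_N)$ is thus birational over $\Q$. Let $\Phi$ be its inverse. For every non-zero polynomial $P$ over $\Q$, the value $P(s)$ is a non-zero Laurent polynomial in the $u_j$. Hence $|P(s)|$ lies between $(\log t)^{-C}$ and $(\log t)^C$ for some $C\in\N$. It follows that $P(\tilde s)\sim P(s)$ whenever $\tilde s_j-s_j\preceq t^{-1/2}$ for all $j$.

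The chain rule gives $\tilde G^{(j)}(t)=\sum_{k\le j}S(j,k)a^kG^{(k)}(a)$, with Stirling numbers $S(j,k)$ and $S(j,j)=1$. For $c\in B_N(G,a)$, put
\[ \tilde s_j:=h^j\sum_{1\le k\le j}S(j,k)\,k!\,a^kc_k . \]
By Lemma~\ref{l-slow}\,a), we have $h-t\preceq\log t$ and $G'(a)\prec a^{-3/4}$. Therefore
\[ \tilde s_j-s_j\preceq s_j\frac{\log t}t+t^ja^{1/2}G'(a)\prec t^{-1/2}. \]
So $w:=\Phi(\tilde s)$ is defined and $w_j\sim u_j$. The map $c\mapsto\tilde s$ is linear and invertible over $\Q(a,h)$.
\end{proof}

\subsection{Adjoining a chain}

Let $(K,i)$ be a partial isomorphism. A \emph{chain} over $K$ is a sequence of pairs $(\fa_m,\mu_m)$, with $\fa_m\in\T\pinf$ and $\mu_m\le\omega_1$, such that
\begin{equation}\label{e-new}
v(L_\gamma\fa_m)\notin\Gamma_K\qquad\text{for all }\gamma<\omega^{\mu_m},
\end{equation}
and which is of one of the following three kinds.
\begin{description}
\item[C1] It has a single term, and $\mu_0=\omega_1$.
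\item[C2] It has a single term, $1\le\mu_0<\omega_1$, and $\lambda_{\mu_0}(\fa_0)=\varphi_0\in K$.
\item[C3] It is infinite and $K$ is $E$-closed. For each $m$, we have $\mu_m<\omega_1$, there is a $\delta<\omega^{\mu_m+1}$ with $v(L_\delta\fa_m)\in\Gamma_K$, and
\[ \lambda_{\mu_m}(\fa_m)=\varphi_m\pm\fa_{m+1}^{\pm1}\qquad\text{with }\varphi_m\in K . \]
\end{description}
Chains of the third kind are analogues of the nested expansions of \cite{BH2}.

A \emph{copy} of a chain is a sequence of elements $\fa_m^*\in\Rs\pinf$ which satisfy the same equations, with $i(\varphi_m)$ in place of $\varphi_m$, and such that $L_\gamma\fa_m$ and $L_\gamma\fa_m^*$ match for all $\gamma<\omega^{\mu_m}$.

\begin{lemma}\label{l-chain}
In case \textup{\textbf{C3}}, we have $\fa_{m+1}\prec L_\gamma\fa_m$ for all $\gamma<\omega^{\mu_m}$. If $\mu_m=0$, then $\log\fa_m=\varphi_m\pm\fa_{m+1}$. The same holds for every copy.
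\end{lemma}

\begin{proof}
Put $\mu:=\mu_m$ and $r:=\lambda_\mu(\fa_m)-\varphi_m$. Since $vr\notin\Gamma_K$, we have $r\preceq\lambda_\mu(\fa_m)\prec L_\gamma\fa_m$. This settles the case in which $r$ is infinite.

Let $r$ be infinitesimal. If $\mu=0$, then $\fa_m\sim\exp\varphi_m\in K$, contrary to \eqref{e-new}. So $\mu\ge1$. Put $a:=L_{\gamma+1}\fa_m$ and $H:=H_{\mu,\gamma+1}$. If $\fa_{m+1}\succeq L_\gamma\fa_m$, then $r\preceq\exp(-a)\prec H'(a)$. By Lemma~\ref{l-approx}\,a), we get $H(a-1)<\varphi_m<H(a+1)$. Thus $a\approx H^{-1}(\varphi_m)\in K$, again contrary to \eqref{e-new}.

The same proof applies to a copy, with $i(K)$ in place of $K$.
\end{proof}

\begin{proposition}\label{p-chain}
Given a chain and a copy of it, $(K,i)$ extends to a partial isomorphism which sends each $\fa_m$ to $\fa_m^*$. Its domain can be taken of the same cardinality as $K$.
\end{proposition}

\begin{proof}
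Put $a_{m,\xi}:=L_\xi\fa_m$ for countable $\xi\le\omega^{\mu_m}$. Let $\cL$ extend $\cL_K$ by constants for the $a_{m,\xi}$ and, for countable $\xi<\beta\le\omega^{\mu_m}$, by the constants $\log G_{\xi,\beta}'(a_{m,\xi})$ and the restrictions to the intervals $[-n,n]$ of the functions $G_{\xi,\beta}^{(k)}(a_{m,\xi}+\cdot)$. We interpret $\cL$ in $\Rs$ by means of the copy. As an $\cL$-structure, $\T$ is tame.

\medskip\noindent\emph{Step 1: finitely many symbols.} Consider finitely many of the new symbols. For each $m$, choose a finite set $X_m$ of ordinals $\le\omega^{\mu_m}$, empty for large $m$, which contains the indices $\xi,\beta$ that occur with this $m$. Arrange that $\xi+1\in X_m$ implies $\xi\in X_m$. In case \textbf{C3}, also arrange that $\omega^{\mu_m}\in X_m$ implies $0\in X_{m+1}$.

If $\xi<\beta$ are consecutive in $X_m$, then either $\beta=\xi+1$ and $G_{\xi,\beta}=\log$, or $\beta$ is a limit and $G_{\xi,\beta}$ is slow. List the pairs $(G_{\xi,\beta},a_{m,\xi})$ of the second kind as $(G_j,a_j)$, and define $h_j$ and $F_j$ as in the previous subsection. Let $\mathbf a$ be the tuple that consists of the $h_j$ and of the $a_{m,\xi}$ with $\xi\in X_m$ and $\xi<\omega^{\mu_m}$.

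Each of our transition functions is a composite of consecutive ones. If $\omega^{\mu_m}\in X_m$, then $a_{m,\omega^{\mu_m}}$ is rational over $K$ in $\mathbf a$. Using the chain rule and $\log(a+\varepsilon)=\log a+\log(1+\varepsilon/a)$, we can therefore express all our symbols in terms of $\cL_K$, $\mathbf a$ and the $F_j^{(k)}$. The same expressions work in both fields.

\medskip\noindent\emph{Step 2: the type of the coefficients.} Fix $N\ge1$. Let $B$ be the product of the boxes $B_N(G_j,a_j)$ in $\T$. Let $\mathbf a^*$ and $B^*$ be the counterparts of $\mathbf a$ and $B$ in $\Rs$. We claim that all tuples $(\mathbf a,c)$ with $c\in B$ and all tuples $(\mathbf a^*,c^*)$ with $c^*\in B^*$ have the same $\cL_K$-type $p_N$ over $K$.

Use Lemma~\ref{l-coord} for each $j$ to pass from $(\mathbf a,c)$ to a tuple of positive coordinates $y_l$. Each of these satisfies
\[ \log y_l-\psi_l\sim\pm z_l,\qquad\psi_l\in K, \]
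where $\psi_l$, the sign and $z_l$ are as follows and do not depend on $c$.
\begin{itemize}
\item If $\mu_m=0$, then the only coordinate attached to $m$ is $\fa_m$. By Lemma~\ref{l-chain}, we can take $\psi_l=\varphi_m$ and $z_l=\fa_{m+1}$.
\item If $\mu_m\ge1$, then we take $\psi_l=0$ and the plus sign. For the coordinate $a_{m,\xi}$ we take $z_l=a_{m,\xi+1}$. If $a_{m,\xi}=a_j$, then for the further coordinates $h_j,w_1,\dots,w_N$ we take $a_{m,\xi+2},\dots,a_{m,\xi+N+2}$. All these indices are distinct, since the next element of $X_m$ is then at least $\xi+\omega$.
\end{itemize}
The $z_l$ are infinite, with $vz_l\notin\Gamma_K$. In case \textbf{C3}, those attached to $m$ satisfy $\fa_{m+1}\preceq z_l\prec\fa_m$, by Lemma~\ref{l-chain}. So we can number the coordinates in such a way that $z_1\succ z_2\succ\cdots$. All this also holds in $\Rs$, with the same numbering, and $z_l$ matches its counterpart $z_l^*$.

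Let $k\in K^>$, and let $q$ be a non-zero rational vector whose first non-zero entry is $q_l$. Then
\begin{equation}\label{e-log}
\log(ky^q)-k'\sim\pm q_lz_l,\qquad k':=\log k+\sum_nq_n\psi_n\in K .
\end{equation}
Since $z_l\not\asymp k'$, the element $\log(ky^q)$ is infinite. Its sign is that of $k'$ if $k'\succ z_l$, and that of $\pm q_l$ otherwise. As $z_l$ and $z_l^*$ match, the sign is the same in $\Rs$. Lemma~\ref{l-val}\,b) now proves the claim. It also shows that the value group of $K\langle\mathbf a,c\rangle$ is $\Gamma_K+\sum_l\Q\,vy_l$.

\medskip\noindent\emph{Step 3: existential sentences.} By Step~1, an existential $\cL$-sentence is equivalent, in both fields, to a finite disjunction of sentences
\[ \exists\varepsilon\ \ \theta\bigl(\mathbf a,\varepsilon,(F_j^{(k)}(\varepsilon_{j,l}))_{j,\ l\le s,\ k<r}\bigr). \]
Here $\theta$ is an $\cL_K$-formula which implies that all $\varepsilon_{j,l}$ lie in a fixed interval $[-n,n]$. Put $N:=rs$. Let $\tilde\theta(\mathbf a,c,\varepsilon)$ be the $\cL_K$-formula obtained by replacing each $F_j$ by $c_{j,1}X+\dots+c_{j,N}X^N$.

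Let $I(\varepsilon)$ be the tuple of interpolation coefficients from Lemma~\ref{l-interp}, where $F_j$ is interpolated at $0$ and at the $\varepsilon_{j,l}$, each repeated $r$ times. In either field, $\varepsilon$ is a witness for our sentence if and only if $\tilde\theta(\mathbf a,I(\varepsilon),\varepsilon)$ holds.

Suppose that there is a witness in $\T$. Since $I(\varepsilon)\in B$, the formula $\exists\varepsilon\,\tilde\theta$ belongs to $p_N$. By definable choice and cell decomposition, there is an $\cL_K$-definable map $\sigma$, continuous on a cell in $p_N$, such that $\tilde\theta(\mathbf a,c,\sigma(\mathbf a,c))$ belongs to $p_N$. By Step~2 and Lemma~\ref{l-interp},
\[ c^*\longmapsto I(\sigma(\mathbf a^*,c^*)) \]
is a continuous internal map of $B^*$ into itself. By Brouwer's theorem it has a fixed point $c^*$. Then $\sigma(\mathbf a^*,c^*)$ is a witness in $\Rs$. The converse is proved in the same way, using Brouwer's theorem in the o-minimal $\cL$-structure $\T$.

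By Theorem~\ref{th-crit}, the $\cL$-structures $\T$ and $\Rs$ are elementarily equivalent. Let $K'$ be the closure in $\T$ of the constants of $\cL$. By Proposition~\ref{p-closed}, it is an elementary substructure, and its elements are definable without parameters. We obtain an $\cL$-elementary embedding $i':K'\to\Rs$ which extends $i$ and sends $\fa_m$ to $\fa_m^*$. Clearly $K'$ has the same cardinality as $K$.

\medskip\noindent\emph{Step 4: the value group of $K'$.} Any $z\in K'$ is a coordinate of a non-singular zero of a square system of $\cL$-terms. Apply Step~1 to the symbols in this system. To evaluate the system and its Jacobian at the zero, we need finitely many derivatives of the $F_j$ at finitely many nodes. Replace each $F_j$ by a polynomial that interpolates these data, as in Lemma~\ref{l-interp}. Our point remains a non-singular zero, now of a map which is $\cL_K$-definable over $(\mathbf a,c)$ for some $N$ and some $c\in B$. So $z\in K\langle\mathbf a,c\rangle$. If $z>0$, then Step~2 gives
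\begin{equation}\label{e-value}
z\asymp ky^q\qquad\text{with }k\in K^>\text{ and }q\text{ rational}.
\end{equation}

\medskip\noindent\emph{Step 5: the hypotheses of Lemma~\ref{l-conf}.} By Lemma~\ref{l-coord}, each $y_l$ is $\asymp$ a Laurent monomial in the $G_j'(a_j)$ and in elements $a_{m,\xi}$ with $\xi<\omega^{\mu_m}$. These elements and their logarithms are values of closed $\cL$-terms, the same in both fields. So \eqref{e-value} gives hypothesis i, as in the proof of Corollary~\ref{c-simple}.

For hypothesis ii, let $z\in K'$ be positive infinite and let $\eta\ge1$. By \eqref{e-value} and \eqref{e-log}, $\log z$ is $\asymp$ an element of $K\pinf$ or an element $a_{m,\xi}$ with $\xi<\omega^{\mu_m}$. In the first case, $L_2z$ is at finite distance from $K$ and we are done. In the second case $L_2z\approx L_{\xi+1}\fa_m$. Put $\mu:=\mu_m$.

If $\eta\le\mu$, then write $\xi+1=\gamma+\tau$, where $\tau<\omega^\eta$ and all Cantor exponents of $\gamma$ are $\ge\eta$. For $\rho<\omega^\eta$ we have $H_{\eta,\rho}=G_{\gamma+\rho,\gamma+\omega^\eta}$ and $\gamma+\omega^\eta\le\omega^\mu$. So $a_{m,\gamma}$ is an $\eta$-anchor by the definition of $\cL$, and $L_2z\approx L_\tau a_{m,\gamma}$.

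If $\eta>\mu$, then we are in case \textbf{C2} or \textbf{C3}. There are $k\in K\pinf$ and $\delta$ with $\omega^\mu\le\delta<\omega^{\mu+1}$ and $L_\delta\fa_m\asymp k$. Hence $L_{\delta+1}\fa_m\approx\log k$. If $\mu=0$, then $\xi=0$ and $L_{\delta+2}z\approx\log k$. If $\mu\ge1$, then Lemma~\ref{l-approx} gives $\lambda_\mu(z)\approx\lambda_\mu(\fa_m)$, whence $L_{\delta+1}z\approx\log k$. In both cases the index is below $\omega^\eta$, and $\log k$ is an $\eta$-anchor.

By Lemma~\ref{l-conf}, $(K',i')$ is a partial isomorphism.
\end{proof}

\subsection{End of the inductive construction}

\begin{proposition}\label{p-E}
Every partial isomorphism extends to one whose domain is $E$-closed.
\end{proposition}

\begin{proof}
We show by induction on $\mu\le\omega_1$ that each $(K,i)$ has an extension of the same cardinality whose positive infinite part is closed under $\lambda_\theta^{-1}$ for all $\theta<\mu$. At limit stages, we run $\omega$ times through the smaller ordinals and take the union.

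To pass from $\mu$ to $\mu+1$, it suffices to adjoin one element $\fa:=\lambda_\mu^{-1}(b)\notin K$, where $b\in K\pinf$ and $K\pinf$ is closed under $E_\gamma$ for all $\gamma<\omega^\mu$. Indeed, we can then alternate this step with the induction hypothesis and take unions.

Put $\fa^*:=\lambda_\mu^{-1}(i(b))$. For $k\in K\pinf$ and $\gamma<\omega^\mu$, we have $k<L_\gamma\fa$ if and only if $\lambda_\mu(E_\gamma k)<b$, and likewise for equality. So $L_\gamma\fa$ and $L_\gamma\fa^*$ match. If $\mu=0$, then we conclude by Corollary~\ref{c-simple}.

Let $\mu\ge1$, and suppose that $L_\gamma\fa\asymp k\in K^>$ for some $\gamma<\omega^\mu$. Then $L_{\gamma+1}\fa=\log k+\varepsilon$, where $\varepsilon$ is the unique finite solution of $H_{\mu,\gamma+1}(\log k+\varepsilon)=b$. So $\varepsilon$ is $\cL_K$-definable, and $\fa\in K$, a contradiction. Hence $(\fa,\mu)$ is a chain of kind \textbf{C2} with copy $\fa^*$, and Proposition~\ref{p-chain} applies.
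\end{proof}

\begin{theorem}\label{th-extend}
Let $(K,i)$ be a partial isomorphism with $K$ $E$-closed. If $y$ and $y^*$ match, then $(K,i)$ extends to a partial isomorphism which sends $y$ to $y^*$.
\end{theorem}

\begin{proof}
We define elements $b_m\in\T\setminus K$ recursively, starting from $b_0:=y$.

If $v(b_m-K)\subseteq\Gamma_K$, then we stop. Otherwise we write $b_m=\varphi_{m-1}\pm\fa_m^{\pm1}$, with $\varphi_{m-1}\in K$, $\fa_m\in\T\pinf$ and $v\fa_m\notin\Gamma_K$. If $v(L_\delta\fa_m)\notin\Gamma_K$ for all $\delta<\omega_1$, then we stop. Otherwise, let $\delta\ge1$ be least with $v(L_\delta\fa_m)\in\Gamma_K$. Define $\mu_m$ by $\omega^{\mu_m}\le\delta<\omega^{\mu_m+1}$, and put $b_{m+1}:=\lambda_{\mu_m}(\fa_m)$.

Define $b_m^*$ and $\fa_m^*$ from $y^*$ by the same formulas. Each $L_\gamma$ is an increasing bijection of $K\pinf$ which commutes with $i$. So $b_m$ matches $b_m^*$, and $L_\gamma\fa_m$ matches $L_\gamma\fa_m^*$ for all $\gamma$.

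If the process does not stop, then we have a chain of kind \textbf{C3} and a copy of it, and Proposition~\ref{p-chain} concludes the proof. If it stops at $b_m$, then we send $b_m$ to $b_m^*$ by Corollary~\ref{c-simple}. If it stops at $\fa_m$, then we send $\fa_m$ to $\fa_m^*$ by Proposition~\ref{p-chain} for the kind \textbf{C1}. In these two cases, we extend further to an $E$-closed domain by Proposition~\ref{p-E}. This domain contains $y$, and $y$ is sent to $y^*$.
\end{proof}

\section{The transfer principle}\label{s-final}

Fix a real tower. For any field $\T$ with a tower, define $\T_\hyp$ as in the introduction, using the tower on $\T\pinf$. Then $\Rs_\hyp$ is a $\kappa$-saturated elementary extension of $\R_\hyp$. Partial isomorphisms preserve quantifier-free formulas of this language.

\begin{theorem}\label{th-main}
The structure $\R_\hyp$ is o-minimal. For every locally tame tower on a field $\T$, every partial isomorphism is an elementary map from $\T_\hyp$ to $\Rs_\hyp$. In particular, $\T_\hyp$ is an elementary extension of $\R_\hyp$.
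\end{theorem}

\begin{proof}
By Proposition~\ref{p-E}, Theorem~\ref{th-extend} and the saturation of $\Rs$, a partial isomorphism can always be extended so that its domain contains a given element of $\T$. If $\T$ realizes all cuts over small subfields, then it can also be extended so that its image contains a given element of $\Rs$. For such $\T$, the partial isomorphisms form a back-and-forth system, so they are elementary.

This applies to $\No$, by Proposition~\ref{p-hyp}. In particular, every finite subset of $\Rs$ lies in the image of a partial isomorphism from $\No$. A set or function definable in a local language of $\Rs$ involves only finitely many parameters. Hence the tower on $\Rs$ is locally tame as well, and the first paragraph applies to $\T=\Rs$.

Let $(K,i)$ be a partial isomorphism from an arbitrary $\T$, with $K$ $E$-closed. The inclusion of $i(K)$ in $\Rs$ is then a partial isomorphism from $\Rs$, with $E$-closed domain. By Theorem~\ref{th-extend}, two elements of $\Rs$ in the same cut over $i(K)$ have the same type over $i(K)$ in $\Rs_\hyp$. By saturation and compactness, every subset of $\Rs$ definable over $i(K)$ is a finite union of points of $i(K)$ and intervals with endpoints in $i(K)\cup\{\pm\infty\}$. Every finite subset of $\Rs$ is contained in some such $i(K)$, for $\T=\No$. So $\Rs_\hyp$ is o-minimal. Moreover, each $i(K)$ is definably closed, hence an elementary substructure of $\Rs_\hyp$.

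We now show by induction on formulas that all partial isomorphisms from $\T$ are elementary. Only existential quantifiers need attention. A witness in $\T$ can be added to the domain. If there is a witness in $\Rs$, then we pass to an $E$-closed domain $K$ and find a witness in the elementary substructure $i(K)$.

The last assertion is the case of the partial isomorphism $(\R,\mathrm{id})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-transfer}]
Combine Proposition~\ref{p-real}, Theorem~\ref{th-main}, and Proposition~\ref{p-hyp} for $e=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-all}]
A formula involves only finitely many $L_{\omega^\mu}$. Their indices $\mu$ lie in the range of some $e$ as in Proposition~\ref{p-hyp}: enumerate the intervals $[\nu,\nu+\omega)$ which contain $0$ or one of these indices, where $\nu$ is zero or a limit, and continue above them. Form $\T_\hyp$ from the resulting tower. By Theorem~\ref{th-main}, it is an o-minimal elementary extension of $\R_\hyp$. The restrictions of our hyperlogarithms to $[a,\infty)$ are definable in it. This proves the second part of a).

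The hyperlogarithms themselves are definable in the pair $(\T_\hyp,\cO)$, where $\cO$ is the convex hull of $\R$. Put $T:=\operatorname{Th}(\R_\hyp)$. As the convex hull of an elementary substructure, $\cO$ is $T$-convex. By van den Dries and Lewenberg \cite{DL}, the theory of models of $T$ with a proper $T$-convex subring is complete and weakly o-minimal. Moreover, an inclusion of such pairs is elementary as soon as the underlying inclusion of models of $T$ is elementary. This gives a) and b).

For c), it remains to see that $\mathbb U_\hyp$ is an elementary substructure of $\T_\hyp$. Any finite tuple in $\mathbb U$ lies in the domain of a partial isomorphism from $\mathbb U$. By Proposition~\ref{p-hahn}, this is also a partial isomorphism from $\T$. By Theorem~\ref{th-main}, the tuple has the same type in both fields.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-germs}]
By o-minimality, a definable $f$ has constant sign on a real half-line $(c,\infty)$. This statement transfers to $\No$, which proves a).

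For b), fix a non-principal ultrafilter on $\N$. The map $f\mapsto(f(n))_n$ embeds $\mathcal H$ into the corresponding ultrapower of $\R_\hyp$, and it commutes with the $\lambda_\mu$. The structure $\No_\hyp$ is an o-minimal elementary extension of $\R_\hyp$ which realizes every cut over every subset. Adjoining one element at a time, we can therefore embed the ultrapower elementarily into $\No_\hyp$ over $\R$.
\end{proof}

\section*{Glossary}

\noindent\begin{tabular}{ll}
$a\approx b$ & $a-b$ is finite\\
$\Rs$ & saturated nonstandard extension of $\R$\\
$\lambda_\mu$ & member of a tower, of strength $\omega^\mu$\\
$H_{\eta,\rho}$ & $\lambda_\eta\circ E_\rho$\\
$G_{\xi,\beta}$ & transition function $L_\beta\circ E_\xi$\\
$\cL_A$ & local language over $A$\\
$\cO_K(U)$ & ring generated over $K$ by the coordinates and basic functions on $U$\\
$B_N(G,a)$ & box around the first $N$ Taylor coefficients of $G$ at $a$
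\end{tabular}

\begin{thebibliography}{99}

\bibitem{ADH} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven. On numbers, germs, and transseries. \emph{Proc. ICM 2018}; arXiv:1711.06936.

\bibitem{ADH2} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven. Maximal Hardy fields. Preprint, 2023.

\bibitem{BH1} V.~Bagayoko, J.~van der Hoeven. The hyperserial field of surreal numbers. arXiv:2310.14873.

\bibitem{BH2} V.~Bagayoko, J.~van der Hoeven. Surreal numbers as hyperseries. arXiv:2310.14879.

\bibitem{BHK} V.~Bagayoko, J.~van der Hoeven, E.~Kaplan. Hyperserial fields. HAL preprint hal-03196388, 2021.

\bibitem{BHM} V.~Bagayoko, J.~van der Hoeven, V.~Mantova. Defining a surreal hyperexponential. HAL preprint, 2020.

\bibitem{BO} A.~Berarducci, M.~Otero. Intersection theory for o-minimal manifolds. \emph{Ann. Pure Appl. Logic} 107 (2001).

\bibitem{Bos} M.~Boshernitzan. Hardy fields and existence of transexponential functions. \emph{Aequationes Math.} 30 (1986).

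\bibitem{CL} R.~Cluckers, L.~Lipshitz. Fields with analytic structure. \emph{J. Eur. Math. Soc.} 13 (2011).

\bibitem{CLR} R.~Cluckers, L.~Lipshitz, Z.~Robinson. Real closed fields with non-standard and standard analytic structure. \emph{J. London Math. Soc.} 78 (2008).

\bibitem{Con} J.~H.~Conway. \emph{On Numbers and Games}. Academic Press, 1976.

\bibitem{vdD} L.~van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{DE} L.~van den Dries, P.~Ehrlich. Fields of surreal numbers and exponentiation. \emph{Fund. Math.} 167 (2001).

\bibitem{DHK} L.~van den Dries, J.~van der Hoeven, E.~Kaplan. Logarithmic hyperseries. \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{DL} L.~van den Dries, A.~Lewenberg. $T$-convexity and tame extensions. \emph{J. Symbolic Logic} 60 (1995).

\bibitem{DMM} L.~van den Dries, A.~Macintyre, D.~Marker. The elementary theory of restricted analytic fields with exponentiation. \emph{Ann. of Math.} 140 (1994).

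\bibitem{Fu} Y.~Fu. Towards trans-exponential o-minimal expansion of $(\R,+,\cdot,0,1,<)$. arXiv:2604.03477.

\bibitem{Gab} A.~Gabrielov. Complements of subanalytic sets and existential formulas for analytic functions. \emph{Invent. Math.} 125 (1996).

\bibitem{Gon} H.~Gonshor. \emph{An Introduction to the Theory of Surreal Numbers}. Cambridge University Press, 1986.

\bibitem{Gra} H.~Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.} 68 (1958).

\bibitem{JW} G.~O.~Jones, A.~J.~Wilkie. Locally polynomially bounded structures. \emph{Bull. London Math. Soc.} 40 (2008).

\bibitem{Kne} H.~Kneser. Reelle analytische L\"osungen der Gleichung $\varphi(\varphi(x))=e^x$ und verwandter Funktionalgleichungen. \emph{J. Reine Angew. Math.} 187 (1950).

\bibitem{Koi} P.~Koiran. The theory of Liouville functions. \emph{J. Symbolic Logic} 68 (2003).

\bibitem{LG} O.~Le Gal. A generic condition implying o-minimality for restricted $C^\infty$-functions. \emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010).

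\bibitem{Mil} C.~Miller. A growth dichotomy for o-minimal expansions of ordered fields. In \emph{Logic: from Foundations to Applications}, Oxford University Press, 1996.

\bibitem{Pad} A.~Padgett. \emph{Sublogarithmic-Transexponential Series}. PhD thesis, University of California, Berkeley, 2022.

\bibitem{Sch} M.~C.~Schmeling. \emph{Corps de transs\'eries}. PhD thesis, Universit\'e Paris VII, 2001.

\bibitem{Whi} H.~Whitney. Analytic extensions of differentiable functions defined in closed sets. \emph{Trans. Amer. Math. Soc.} 36 (1934).

\bibitem{Wil} A.~J.~Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. \emph{J. Amer. Math. Soc.} 9 (1996).

\end{thebibliography}

\end{document}
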